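# MEASURABLE CLASSIFICATION OF SMOOTH VOLUME-PRESERVING ACTIONS OF HIGHER-RANK LATTICES

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We show that every ergodic, volume-preserving $C^\infty$ action of a higher-rank lattice on a closed manifold is measurably isomorphic to an affine action on a finite union of double coset spaces $K\backslash H/\Delta$. This answers the measurable form of Zimmer's classification question for smooth lattice actions. No hyperbolicity, invariant geometric structure, dimension bound, or analyticity is assumed. We also show that the fiber entropy of an arbitrary ergodic invariant measure is given by a finite-dimensional representation. The proofs combine the product structure of entropy along coarse Lyapunov foliations with a closing lemma for almost equivariant measurable maps.

## 1. INTRODUCTION

The aim of this paper is to identify, as measure-preserving systems, all ergodic volume-preserving $C^\infty$ actions of higher-rank lattices on closed manifolds. The classification appears in Theorem 2.1. Along the way we compute the entropy of every ergodic invariant measure of a $C^\infty$ action; see Theorem 2.2.

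In his 1986 ICM address, Zimmer asked whether ergodic volume-preserving actions in higher rank are accounted for by translations on homogeneous spaces, automorphisms of nilmanifolds, isometric actions, and their modifications [Zim2]. The blow-ups of Katok and Lewis [KL] show that one cannot expect a smooth, or even a continuous, conjugacy to an algebraic model. Those examples are nevertheless measurably isomorphic to algebraic actions.

Classification theorems have been proved under several additional hypotheses. Zimmer showed that actions preserving a measurable Riemannian metric have discrete spectrum [Zim3]. Under uniform hyperbolicity assumptions, smooth classifications were obtained for Cartan actions in [GS], for totally partially hyperbolic accessible actions of Lie groups in [DSVX], and for volume-preserving Anosov actions of lattices in [LM]. Brown and Lee found measurable toral models for positive entropy actions of lattices in $\mathrm{SL}(n,\mathbb R)$ on $n$-manifolds [BrL]. Closest to our work is the theorem of Rodriguez Hertz and Wang [RHW]: a *real-analytic* action preserving an ergodic volume is analytically conjugate, on an open set of full volume, to an affine action. They also describe an extension to all invariant measures of analytic actions.

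Cocycle superrigidity linearizes the action formally at almost every point, by a representation $V$ of the ambient Lie group $G$. The argument of [RHW] starts from the convergence of these formal series, which is not available in the $C^\infty$ category. In a direction contracted by some element of $G$, dynamics can replace convergence. In the space $V^G$ of fixed vectors nothing is contracted, and an error that vanishes to infinite order cannot be removed in this way. This is the main difficulty of the paper. We obtain a measurable conjugacy for all $C^\infty$ actions; we do not prove that it is smooth on an open set.

The proof has four parts.

(1) Brown, Rodriguez Hertz, and Wang proved that the entropy of a smooth $\mathbb Z^d$-action is the sum of its entropies along coarse Lyapunov foliations [BRHW1]. We apply their formula to *every* smooth realization of the given measure-preserving system. Each realization carries groups of translations along coarse Lyapunov manifolds, and the formula forces these groups to be the same in all realizations. This supplies the regularity needed to take Lie brackets. The construction of translations from a singular ergodic element goes back to Katok and Spatzier [KS], and it is combined with the entropy formula in [RHW].

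(2) We prove that an almost equivariant measurable map into a smooth action is close to an equivariant one (Proposition 4.1). For maps defined on a single point, this is a form of Stowe's theorem on fixed points [Sto]. Our use of property (T) is in the spirit of [FM2] and [KT].

(3) The closing lemma turns formal displacements along $V^G$ into equivariant maps. We show that these preserve volume and generate a Lie group. As in [RHW], we average over displacements. Since our maps are only measurable, absolute continuity is replaced by a count of entropy scale by scale, as in [HS].

(4) We assemble these symmetries into one Lie group and show that it has finitely many orbits. The assembly uses commutator relations in the manner of Steinberg; compare [SV, DSVX, RHW].

## 2. STATEMENT OF RESULTS

### 2.1. Standing hypotheses.

Let $G$ be the group of real points of a connected, simply connected, semisimple real algebraic group all of whose simple factors have real rank at least $2$. Let $\Gamma\subset G$ be a lattice, uniform or not. Let $\Gamma$ act by $C^\infty$ diffeomorphisms on a closed manifold $M$ of dimension $n\ge1$, preserving an ergodic Borel probability measure $\mu$.

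### 2.2. Classification of volume-preserving actions.

**Theorem 2.1.** *Suppose $\mu$ is given by a smooth positive density. Then there are*

(a) *a Lie group $H$ with finitely many components, and a continuous action $h\mapsto g\cdot h$ of $G$ on $H$ by automorphisms;*

(b) *a compact subgroup $K\subset H$, fixed pointwise by $G$, with $\dim H-\dim K=n$;*

(c) *lattices $\Delta_1,\dots,\Delta_k$ in $H$, and an action of $\Gamma$ on $X=\bigsqcup_i H/\Delta_i$ satisfying*
$$\gamma(hx)=(\gamma\cdot h)\,\gamma(x)\qquad(\gamma\in\Gamma,\ h\in H,\ x\in X),$$

*such that $(M,\mu)$ is measurably and $\Gamma$-equivariantly isomorphic to $K\backslash X$. Here each $H/\Delta_i$ carries its invariant measure of mass $1/k$.*

The identity in (c) says that $\Gamma$ acts by affine maps. If every finite-index subgroup of $\Gamma$ is ergodic on $M$, then $k=1$.

### 2.3. Entropy of arbitrary invariant measures.

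Let $A=\exp\mathfrak a$ be the identity component of a maximal split torus of $G$. We regard weights as functions on $A$, and write $U_\lambda$ for the weight spaces of a $G$-module $U$. Let $\hat\mu$ be the $G$-invariant measure induced by $\mu$ on $(G\times M)/\Gamma$. Write $h_{\hat\mu}(a\mid G/\Gamma)$ for entropy relative to the factor $G/\Gamma$.

**Theorem 2.2.** *For every ergodic invariant $\mu$ there is a submodule $W$ of the superrigidity representation of the derivative cocycle such that*
$$h_{\hat\mu}(a\mid G/\Gamma)=\sum_{\lambda(a)>0}\lambda(a)\dim W_\lambda\qquad\text{for all }a\in A.$$

## 3. PRELIMINARIES

A *$\Gamma$-space* is a standard probability space with a measure-preserving action of $\Gamma$. Maps on such spaces are measurable and are identified when they agree almost everywhere. Groups of measure-preserving automorphisms carry the weak topology.

### 3.1. Superrigidity.

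**Theorem 3.1** ([Zim1], [FM1, Theorem 1.4]). *A log-integrable cocycle over an ergodic $\Gamma$-space, with values in a real linear algebraic group, is cohomologous in that group to $\pi(\gamma)\kappa(\gamma,\omega)$. Here $\pi$ is a continuous homomorphism of $G$, and $\kappa$ takes values in a compact group centralizing $\pi(G)$.*

In particular, a log-integrable cocycle of affine maps of $\mathbb R^d$ has an equivariant section, since $\pi(G)$ and the compact group have a common fixed point. We use two other standard facts.

(F1) An equivariant map from an ergodic $\Gamma$-space to a finite-dimensional $G$-module, or to one of its Grassmannians, is constant, and its value is fixed by $G$ (see [Fur, RHW]).

(F2) An element of $A$ that is nontrivial in every simple factor is ergodic in every ergodic probability-preserving $G$-action [Zim1]. By the rank hypothesis, the kernel of any weight contains such an element.

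Applying Theorem 3.1 to the derivative, we obtain a representation $\pi$ on $V=\mathbb R^n$, a compact group $K\subset\mathrm{GL}(V)$, and frames $F_0(m)\colon V\to T_mM$ with
$$D\gamma\,F_0(m)=F_0(\gamma m)\pi(\gamma)\kappa(\gamma,m).$$
Set
$$X=M\times K,\qquad \mu_X=\mu\times\mathrm{Haar},\qquad\gamma(m,k)=(\gamma m,\kappa(\gamma,m)k).$$
Taking $K$ to be the Mackey group of $\kappa$, we may assume that $X$ is ergodic. Let $\iota(m,k)=m$ and $F(m,k)=F_0(m)k$. Then $D\gamma\,F(x)=F(\gamma x)\pi(\gamma)$. From now on we omit the names of representations.

### 3.2. Property (T) and tails.

Fix a finite symmetric generating set $\Sigma\ni e$ of $\Gamma$. By property (T) there is $\theta\in(0,1)$ such that averaging over $\Sigma$ has norm at most $\theta$ in every orthogonal representation without invariant vectors [BHV]. With $C_0=(1-\theta)^{-1}$, vectors in such a representation satisfy
$$\|\xi\|\le C_0\max_{\sigma\in\Sigma}\|\sigma\xi-\xi\|.\tag{1}$$
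Hence there is $\eta_0>0$ such that $\mathbb P(\Sigma B)\ge(1+\eta_0)\mathbb P(B)$ whenever $(\Omega,\mathbb P)$ is an ergodic $\Gamma$-space and $\mathbb P(B)\le1/2$.

For functions $\varphi\ge0$ and numbers $\varepsilon\ge 0$ depending on parameters, write $\varphi=O^*(\varepsilon)$ if
$$\int\varphi^c\le C\varepsilon^c$$
for some $c,C>0$ independent of the parameters. Such estimates can be added, multiplied, and composed with measure-preserving maps. We write $O_P$ and $o_P$ for the usual estimates in probability. Riemannian distances $d$ are truncated at $1$, and $s=s'+O^*(\varepsilon)$ means $d(s,s')=O^*(\varepsilon)$.

**Lemma 3.2.** *Let $u,\varphi\ge0$ be functions on an ergodic $\Gamma$-space with $u(\sigma\omega)\le\Lambda(u(\omega)+\varphi(\omega))$ for $\sigma\in\Sigma$, where $\Lambda\geq1$. If $\varphi=O^*(\varepsilon)$ and $\mathbb P(u>\varepsilon)\le1/2$, then $u=O^*(\varepsilon)$. The constants depend only on $\Lambda$ and on the constants for $\varphi$.*

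*Proof.* If $u(\omega)>2\Lambda t$, then $u>t$ or $\varphi>t$ at every $\sigma\omega$. Thus for $t\ge\varepsilon$,
$$(1+\eta_0)\,\mathbb P(u>2\Lambda t)\le\mathbb P(u>t)+\mathbb P(\varphi>t).$$
Iterating gives a polynomial tail for $u/\varepsilon$. $\square$

### 3.3. Models.

A *bounded $\Gamma$-manifold* is a complete Riemannian manifold $N$ of bounded geometry on which each element of $\Gamma$ acts with bounded derivatives of every order. Given a $G$-module $U$ of dimension $\dim N$, let $\mathrm{Fr}(N)$ be the bundle of isomorphisms $p\colon U\to T_xN$. The Levi-Civita connection gives it a metric invariant under the right action of $\mathrm{GL}(U)$. With the action $p\mapsto D\gamma\circ p\circ\gamma^{-1}$, it is again a bounded $\Gamma$-manifold.

**Definition 3.3.** A *model* is an equivariant map $j\colon X\to N$ to a bounded $\Gamma$-manifold, together with a $G$-module $U$ and an equivariant lift $F_j\colon X\to\mathrm{Fr}(N)$. It is *faithful* if $j$ is injective almost everywhere.

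Products of models are models, and $(\iota,F)$ is a model. By Lemma 3.2, $\|F_j^{\pm1}\|=O^*(1)$. The next lemma is a known consequence of superrigidity; compare [RHW].

**Lemma 3.4.** *Every model admits a measurable family of $\infty$-jets $\psi_x\colon(U,0)\to(N,j(x))$ with $D_0\psi_x=F_j(x)$ and $\gamma\psi_x=\psi_{\gamma x}\gamma$. Moreover, $j^1:=F_j$ is itself a model, with module $U\oplus\mathfrak{gl}(U)$.*

*Proof.* Apply Theorem 3.1 to the cocycle of $r$-jets in exponential charts. Reductive subgroups of the jet group are conjugate into $\mathrm{GL}(U)$, so there are $r$-jets of charts in which the cocycle is linear. After composing with linear maps, their derivatives are $F_j(x)$, and the cocycle is then $\gamma$.

Two such families of $r$-jets differ by an equivariant map into the module of polynomial maps. By (F1) this is a constant commuting with $G$. Hence the families for different $r$ can be chosen compatibly.

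The derivative at $(0,\mathrm{Id})$ of $(v,B)\mapsto D_v\psi_x\circ B$ is an equivariant frame over $j^1$. $\square$

We regard $\psi$ as part of the model and use product jets on products. We fix the faithful model $j_0=\iota^1=F$.

### 3.4. The suspension and the product structure of entropy.

Let $Y=(G\times X)/\Gamma$, with its ergodic $G$-invariant probability measure $\nu$. A model induces a $G$-equivariant map $j\colon Y\to\hat N=(G\times N)/\Gamma$. For $y=[g,x]$, put $F_j(y)=F_j(x)g^{-1}$ and $\psi_y=\psi_x\circ g^{-1}$. These frames and jets along the fibers are $G$-equivariant. In particular, the fiberwise Lyapunov exponents of $A$ are the weights of $U$.

We identify the fibers with $N$ using the fundamental domain of [BRHW2, Section 2]. On this domain, $\log\|g\|$ and the word length of the return cocycle lie in every $L^p$, $p<\infty$. So, along almost every orbit and for large $k$, the maps by which $a^k$ acts on fibers, and their inverses, have $C^i$ norm at most $e^{C_ik}$. The charts constructed there show that lattices $\mathbb Z^d\subset A$ act on $(\hat N,j_*\nu)$ as required by the standing hypotheses of [BRHW1]. The construction is stated for compact $N$, but uses only uniform charts on $N$ and bounds on the derivatives of the generators.

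A *coarse weight* $\chi$ is an open ray in $\mathfrak a^*$. Let $U^\chi=\bigoplus_{\lambda\in\chi}U_\lambda$, and let $\mathscr W^\chi_j$ be the fiberwise coarse Lyapunov foliation tangent to $F_jU^\chi$. We use the following results of [BRHW1], numbered as in its 2016 version.

(E1) (Theorem 13.1, applied to the partition into fibers.) If $j$ is faithful, then
$$h_\nu(a\mid G/\Gamma)=\sum_{\chi(a)>0}h_\nu(a\mid\mathscr W^\chi_j).$$

(E2) (Claim 12.1.) The entropy along an invariant tame foliation expanded by $a$ equals $H_\nu(a^{-1}\xi\mid\xi)$ for an increasing partition $\xi$ subordinate to it. It is therefore unchanged on passing to an invariant tame subfoliation that carries the conditional measures.

(E3) (Theorem 7.2.) If the conditional measures along such a foliation are absolutely continuous, this entropy is the sum of the exponents tangent to it.

Here *tame* means that the local $C^{1+\text{Hölder}}$ geometry of the leaves degenerates subexponentially along orbits.

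## 4. KEY PROPOSITION: CLOSING ALMOST EQUIVARIANT MAPS

Fix a complete manifold $N$ of bounded geometry and $\Lambda\ge1$. Let $(\Omega,\mathbb P)$ be an ergodic $\Gamma$-space. Let $\alpha\colon\Gamma\times\Omega\to\mathrm{Diff}(N)$ be a cocycle such that the first two derivatives of $\alpha(\sigma,\omega)$, $\sigma\in\Sigma$, are bounded by $\Lambda$. The *defect* of $s\colon\Omega\to N$ is
$$\partial s(\omega)=\max_{\sigma\in\Sigma}d\big(s(\sigma\omega),\alpha(\sigma,\omega)s(\omega)\big).$$
Constants in this section do not depend on $\Omega$, $\alpha$, or $s$.

**Proposition 4.1.** *If $\partial s=O^*(\varepsilon)$ and $\varepsilon$ is sufficiently small, then there is $s'$ with $\partial s'=0$ and $s'=s+O^*(\varepsilon)$.*

The proof alternates two steps. The first shrinks the set where the defect is large.

**Lemma 4.2.** *There are $p_0,C_1,R>0$ with the following property. If $\mathbb P(\partial s>\varepsilon)\le p\le p_0$, then there is $s'$ with $\mathbb P(\partial s'>R\varepsilon)\le p/2$ and $\mathbb P(s'\ne s)\le C_1p$.*

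We may assume $R\ge2$. Call $s$ *$\varepsilon$-regular* if $\mathbb P(\partial s>R^k\varepsilon)\le2^{-k}$ for all $k\ge0$. Iterating Lemma 4.2 produces a sequence that is eventually constant almost everywhere. Its limit $\hat s$ satisfies
$$\mathbb P(\hat s\ne s)\le2C_1p,\qquad\mathbb P(\partial\hat s>R^k\varepsilon)\le(1+2C_1|\Sigma|)\,2^{-k}p.$$
Hence there is $p_1>0$ such that:

(∗) If $\mathbb P(\partial s>\varepsilon)\le p_1$, then $s$ agrees with an $\varepsilon$-regular map outside a set of measure $1/4$.

The second step reduces the typical size of the defect.

**Lemma 4.3.** *There are $\varepsilon_0,C_2>0$ such that, if $s$ is $\varepsilon$-regular and $\varepsilon\le\varepsilon_0$, there is an $(\varepsilon/2)$-regular $s'$ with $\mathbb P(d(s,s')>C_2\varepsilon)\le1/4$.*

*Proof of Proposition 4.1.* Choose $C$ with $\mathbb P(\partial s>C\varepsilon)\le p_1$. Then (∗) gives a $C\varepsilon$-regular map $s_0$, and Lemma 4.3 gives successive $2^{-k}C\varepsilon$-regular maps $s_k$. The function $u=d(s_k,s_{k+1})$ satisfies $u\circ\sigma\le\Lambda u+\partial s_k+\partial s_{k+1}$. By Lemma 3.2, $u=O^*(2^{-k}\varepsilon)$ uniformly in $k$. Likewise $d(s,s_0)=O^*(\varepsilon)$. Summing $c$-th moments for a small $c\le 1$, we see that $s_k$ converges almost everywhere to a map with the required properties. $\square$

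### 4.1. Proof of Lemma 4.2.

Take $C_1=15C_0^2$ and $p_0=(30C_0)^{-2}$. Suppose that for every integer $R$ there is a counterexample $(\Omega,\alpha,s,\varepsilon,p)$; we suppress the index $R$. Put $s^g(\omega)=\alpha(g,\omega)^{-1}s(g\omega)$, so that
$$s^{g\gamma}(\omega)=\alpha(\gamma,\omega)^{-1}s^g(\gamma\omega).\tag{2}$$
Taking the inner limit along a nonprincipal ultrafilter, define
$$\Phi(g,h)=\lim_{T\to\infty}\lim_R\ p^{-1}\,\mathbb P\big(d(s^g,s^h)>T\varepsilon\big).$$
By (2), $\Phi$ is right-invariant. It satisfies the triangle inequality and $\Phi(\sigma,e)\le1$, so it is finite.

Let $Q\subset\Gamma$ be finite. Let $\Omega'$ be the set on which some $d(s^g,s^h)$, $g,h\in Q$, lies in $(T\varepsilon,2\Lambda T\varepsilon]$. Since the limit in $T$ exists, $\lim_R\mathbb P(\Omega')/p$ tends to $0$ as $T\to\infty$. For $\omega\notin\Omega'$, the condition $d(s^g(\omega),s^h(\omega))\le T\varepsilon$ defines an equivalence relation $g\sim_\omega h$ on $Q$. For $c\colon Q\to\mathbb R$, set
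$$\|c\|_\omega^2=\sum_{\text{classes }B}\Big(\sum_{g\in B}c(g)\Big)^2.$$
If $\sum c=0$, this equals $-\sum_{g\not\sim_\omega h}c(g)c(h)$. Therefore
$$\lim_{T\to\infty}\lim_R\ p^{-1}\int_{\Omega\smallsetminus\Omega'}\|c\|_\omega^2=-\sum_{g,h}c(g)c(h)\Phi(g,h).\tag{3}$$
In particular, $\Phi$ is conditionally negative definite. By the Delorme–Guichardet theorem [BHV], $\Phi(g,h)=\|g^{-1}\xi-h^{-1}\xi\|^2$ for a vector $\xi$ in an orthogonal representation without invariant vectors. By (1), $\|\xi\|\le C_0$. The right side of (3) is $2\|\sum c(g)g^{-1}\xi\|^2$.

Let $\eta\in(0,1)$, and choose $k$ with $8C_0^2\theta^{2k}<\eta$. Let $\mathsf m$ be the $k$-th convolution power of the uniform measure on $\Sigma$, let $\mathsf m\sigma$ be its right translate, and take $Q=\Sigma^{k+1}$. By (3), we may fix $T$ and then an index $R>\Lambda T$ such that, for all $\sigma\in\Sigma$,
$$\mathbb P(\Omega')\le\eta p,\qquad\int_{\Omega\smallsetminus\Omega'}\|\mathsf m-\mathsf m\sigma\|_\omega^2\le\eta p,\qquad\int_{\Omega\smallsetminus\Omega'}\|\mathsf m-\delta_e\|_\omega^2\le9C_0^2p.\tag{4}$$

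Let $\varphi(\omega)$ be the largest $\mathsf m$-mass of a class, and put $\varphi=1$ on $\Omega'$. Suppose $\omega,\sigma\omega\notin\Omega'$. By (2), for $g,h\in\Sigma^k$ we have $g\sim_{\sigma\omega}h$ if and only if $g\sigma\sim_\omega h\sigma$. Hence $|\varphi(\sigma\omega)-\varphi(\omega)|\le\|\mathsf m-\mathsf m\sigma\|_\omega$. By (4),
$$\|\varphi\circ\sigma-\varphi\|_2^2\le3\eta p,\qquad\int\varphi\ge1-3C_0\sqrt p\ge0.9.$$
Now (1) and Chebyshev's inequality give $\mathbb P(\varphi\le0.8)\le300C_0^2\eta p$.

Where $\omega\notin\Omega'$ and $\varphi(\omega)>0.8$, let $s'(\omega)=s^g(\omega)$ for some $g\in\Sigma^k$ in the majority class, taking $g=e$ when possible. Elsewhere let $s'=s$. If $s'(\omega)\ne s(\omega)$, then $\|\mathsf m-\delta_e\|_\omega>0.8$. So $\mathbb P(s'\ne s)\le C_1p$.

Outside a set of measure $O(\eta p)$, for every $\sigma$ the majority classes at $\omega$ and $\sigma\omega$ exist and $\|\mathsf m-\mathsf m\sigma\|_\omega<1/2$. The majority classes of $\mathsf m$ and $\mathsf m\sigma$ at $\omega$ then coincide, and (2) gives $\partial s'(\omega)\le\Lambda T\varepsilon<R\varepsilon$. For small $\eta$ this contradicts the choice of the counterexample. $\square$

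### 4.2. Proof of Lemma 4.3.

Suppose there is a sequence of counterexamples with $\varepsilon\to0$ and $C_2\to\infty$. Use orthonormal frames at $s(\omega)$ to define charts $\phi_\omega(v)=\exp_{s(\omega)}(\varepsilon v)$, $v\in\mathbb R^d$. Let $\beta(\gamma,\omega)$ be the affine part at $0$ of
$$\phi_{\gamma\omega}^{-1}\circ\alpha(\gamma,\omega)\circ\phi_\omega.\tag{5}$$
When $d(s(\gamma\omega),\alpha(\gamma,\omega)s(\omega))$ exceeds a small fixed radius, set $\beta(\gamma,\omega)=\mathrm{Id}$ instead. The probability of this event tends to $0$.

For fixed $\gamma$, the linear part of $\beta$ and its inverse are bounded. The translation part is $O^*(1)$ by regularity. On any fixed ball, (5) differs from $\beta$ by $o_P(1)$.

Thus the laws of the arrays $\mathbf b(\omega)=(\beta(\gamma,\gamma'\omega))_{\gamma,\gamma'}$ are tight in $\mathrm{Aff}(\mathbb R^d)^{\Gamma\times\Gamma}$. Pass to a weak limit. The limit is shift-invariant. It is ergodic, because the variance bound given by (1) passes to the limit for bounded continuous functions. The coordinates $(\gamma,e)$ form a log-integrable affine cocycle over it. By Theorem 3.1, this cocycle has an equivariant section.

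By Lusin's theorem, there is then a bounded continuous $\mathbb R^d$-valued function $b$ of the array whose defect is less than $1/4$ with probability greater than $1-p_1/2$. This is an open condition on the array, so the same bound holds far along the sequence.

Put $s''(\omega)=\phi_\omega(b(\mathbf b(\omega)))$. Far along the sequence,
$$d(s,s'')\le\varepsilon\sup|b|,\qquad\mathbb P(\partial s''>\varepsilon/2)\le p_1.$$
Applying (∗) to $s''$ gives a contradiction. $\square$

## 5. TRANSLATIONS ALONG COARSE LYAPUNOV MANIFOLDS

In Sections 5 and 6, $\mu$ is any ergodic invariant measure.

### 5.1. Linear coordinates on leaves.

The following is a nonstationary form of Sternberg's linearization argument.

**Lemma 5.1.** *For every model $j$ and coarse weight $\chi$, there is a measurable family of $C^\infty$ diffeomorphisms $E_y\colon U^\chi\to\mathscr W_j^\chi(j(y))$ with jet $\psi_y|_{U^\chi}$ at $0$ and $aE_y=E_{ay}a$ for $a\in A$. If $\chi(a)\neq0$, the first two derivatives of $E_y$ on the unit ball grow subexponentially along $a$-orbits.*

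*Proof.* Fix $a$ with $\chi(a)<0$, and let $U^s\supset U^\chi$ be the subspace it contracts. Realize the $r$-jet of $\psi_y$ by a polynomial in exponential coordinates. Its norm is log-integrable by Lemma 3.2 and Section 3.4, and so grows subexponentially along orbits.

On $U^s$ put $E_y^{(k)}=a^{-k}\psi_{a^ky}a^k$. The maps $\psi_{a^ky}$ and $a^{-1}\psi_{a^{k+1}y}a$ have the same $r$-jet. Hence, on bounded sets and for large $k$, the $C^i$ distance between $E_y^{(k)}$ and $E_y^{(k+1)}$ is at most $e^{(C_i'-cr)k}$, where $c>0$ and $C_i'$ do not depend on $r$. The same estimate shows that the limit $E_y$ is independent of large $r$. It is therefore $C^\infty$, has jet $\psi_y|_{U^s}$, and satisfies $aE_y=E_{ay}a$.

Applied at return times to a set where $C^{r+1}$ norms are bounded, the estimate also shows that an $a$-equivariant family of smooth maps on a contracted subspace is determined by its jets. So $E$ is $A$-equivariant, and its restriction to $U^\chi$ is independent of $a$.

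Let $L(y)$ be the logarithm of the supremum of $1+\|DE_y\|+\|D^2E_y\|^{1/2}$ on the unit ball. The identity $E_y=a^{-1}E_{ay}a$ bounds $L-L\circ a$ above by an integrable function. This implies $L(a^ky)=o(|k|)$.

It follows that $E_y$ maps $U^s$ into the fiberwise stable manifold of $a$. It is a local diffeomorphism at $0$, and hence a global diffeomorphism by equivariance and recurrence. Intersecting stable manifolds for all $a$ with $\chi(a)<0$ gives the claim for $U^\chi$. $\square$

### 5.2. Translation groups.

**Proposition 5.2.** *For every $\chi$ there is a connected Lie group $S^\chi$ of fiber-preserving automorphisms of $(Y,\nu)$, normalized by $A$, with the following properties.*

(a) *For every faithful model $j$, the set*
$$S_j=\{v\in U^\chi:\ y\mapsto E_y(v)\text{ has law }j_*\nu\}$$
*is a submanifold. The relation $j(\tau y)=E_y(v)$ defines an $A$-equivariant diffeomorphism between $S^\chi$ and $S_j$.*

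(b) *Writing $\mathrm{Lie}(S^\chi)=\bigoplus_{\lambda\in\chi}\mathfrak s_\lambda$, we have*
$$h_\nu(a\mid G/\Gamma)=\sum_{\lambda(a)>0}\lambda(a)\dim\mathfrak s_\lambda.\tag{6}$$

*Proof.* First fix a faithful $j$ and identify $Y$ with its image. Write $T_v(y)=E_y(v)$. The set $S_j$ is closed and $A$-invariant. By (F2), choose an ergodic $b\in\ker\chi$. It acts trivially on $U^\chi$, so it commutes with each $T_v$.

Pull back the leafwise measure of $\nu$ along $\mathscr W^\chi_j$ by $E_y$. Its projective class is a $b$-invariant function of $y$, hence is the class of a fixed measure $\mathfrak m$. By Fubini's theorem, for $\mathfrak m$-almost every $v$ the point $T_v(y)$ is almost surely Birkhoff generic for $(b,\nu)$. Since $(T_v)_*\nu$ is $b$-invariant, it equals $\nu$. Thus $\mathfrak m$ is carried by $S_j$.

For $w\in S_j$, the diffeomorphism $E_y^{-1}E_{T_wy}$ of $U^\chi$ is a $b$-invariant function of $y$. So it is a constant $\rho_w$, and
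$$\rho_w(0)=w,\qquad T_vT_w=T_{\rho_w(v)}.$$
Thus $\rho_w$ preserves $S_j$. Taking $v=\rho_w^{-1}(0)$ shows that $T_w$ is invertible. Hence $S_j$ is a group, acting effectively on $U^\chi$ through the maps $\rho_w$.

We check that this action is continuous. If $w_i\to w$, then $T_{w_i}\to T_w$ weakly, so $E_{T_{w_i}y}\to E_{T_wy}$ in measure. Along a subsequence and for a typical $y$, we get $E_y\rho_{w_i}\to E_y\rho_w$ locally uniformly. Let $B$ be a closed ball about $0$, and let $B'$ be a closed ball containing $\rho_w(B)$ in its interior. The compact sets $E_y(\partial B')$ and $E_y\rho_w(B)$ are disjoint. So for large $i$ the connected set $\rho_{w_i}(B)$, which contains $w_i$, lies in $B'$. Since $E_y$ embeds $B'$, we have $\rho_{w_i}\to\rho_w$ uniformly on $B$.

By the theorems of Ellis and Bochner–Montgomery (see [MZ, Chapter V]), $S_j$ is a Lie group acting smoothly. It is the closed orbit of $0$, hence a submanifold. It is connected because $A$ contracts it.

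The sets $E_y(S_j)$ form an invariant subfoliation of $\mathscr W^\chi_j$ carrying its conditional measures. This subfoliation is tame by Lemma 5.1. Since $S_j$ preserves $\nu$, the conditional measures along it are Haar measures. Now (E1)–(E3) give (6), with the Lie algebra of $S_j$ on the right.

It remains to compare two faithful models $j$ and $j'$. Projection gives a continuous, $A$-equivariant inclusion $S_{j\times j'}\subset S_j$ of groups of automorphisms. Formula (6) holds for both models with the same left side. Hence all weight spaces have equal dimensions, and the two connected groups coincide. By symmetry, they also coincide with $S_{j'}$. $\square$

For $u\in\mathfrak s_\lambda$, let $\varphi_u^t$ be the corresponding flow. Let $j$ be any model. Applying Proposition 5.2 to $j\times j_0$, we see that almost every curve $t\mapsto j(\varphi_u^ty)$ has a smooth version. Its velocity is $F_j(\varphi^t_uy)u_j$ for a constant $u_j\in U_\lambda$ depending linearly on $u$.

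**Claim 5.3.** *The map $u\mapsto u_\iota$ from $\mathfrak s_\lambda$ to $V_\lambda$ is injective. If $\mu$ is smooth, it is bijective.*

*Proof.* If $u_\iota=0$, the flow preserves $\iota$. Then $F(\varphi_u^ty)=F(y)k_t(y)$ with $k_t(y)\in K$. Equivariance gives $k_{e^{\lambda(a)}t}(ay)=k_t(y)$, so the law of $k_t$ is independent of $t>0$. As $k_t\to e$ in measure when $t\to0$, the flow is trivial.

If $\mu$ is smooth, Pesin's formula for random diffeomorphisms [BL] gives
$$h_\nu(a\mid G/\Gamma)\ge h_{\hat\mu}(a\mid G/\Gamma)=\sum_{\lambda(a)>0}\lambda(a)\dim V_\lambda.$$
Comparison with (6) proves surjectivity. $\square$

## 6. THE LIE ALGEBRA OF TRANSLATIONS AND PROOF OF THEOREM 2.2

### 6.1. Derivations.

Let $\mathcal A$ be the algebra of functions $f\circ j$ on $Y$, where $j$ is any model and $f\in C^\infty(\hat N)$. For $v\in U$, the function $df(F_jv)$ is a smooth function of $j^1$, and so belongs to $\mathcal A$.

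Let $\mathfrak d$ be the space of operators $D$ on $\mathcal A$ such that, for every model, there is $D_j\in U$ with
$$D(f\circ j)=df(F_jD_j).$$
The group $G$ acts on $\mathfrak d$ by conjugation, and $D\mapsto D_j$ is equivariant. If $D_{j^1}=(v,B)$ and $D'_{j^1}=(v',B')$, then in the chart $\psi_y$ one computes $(DD'-D'D)_j=Bv'-B'v$. So $\mathfrak d$ is a Lie algebra. As usual for left actions, we use the bracket opposite to the commutator.

Differentiation along $\varphi_u^t$ defines an element $D_u\in\mathfrak d$. The Lie algebra $\mathfrak g$ also acts on $\mathcal A$. Suppose each of $\varphi_1,\dots,\varphi_q$ is a $G$-conjugate of a flow $\varphi_u$ or a one-parameter subgroup of $G$, and let $D_1,\dots,D_q$ be the generators. Apply Taylor's formula along each flow in turn, using invariance of $\nu$. For $f\in\mathcal A$ this gives
$$f\circ\varphi_1^{t_1}\cdots\varphi_q^{t_q}=\big[e^{t_qD_q}\cdots e^{t_1D_1}\big]_{\le r}f+O_P(\max|t_i|^{r+1}),\tag{7}$$
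where the brackets denote truncation at total degree $r$.

### 6.2. Finite dimensionality.

Let $W\subset\mathfrak d$ be the span of the $G$-translates of all the $D_u$, and let $\mathfrak l$ be the Lie algebra it generates.

**Proposition 6.1.** *The algebra $\mathfrak l$ is finite-dimensional, $\mathfrak l=W\oplus\mathfrak l^G$, and $\mathfrak l_\lambda=\{D_u:u\in\mathfrak s_\lambda\}$ for $\lambda\ne0$.*

*Proof.* Let $j$ be faithful, and let $W_j\subset\mathfrak l_j$ be the images of $W$ and $\mathfrak l$ in $U$. We first show
$$(\mathfrak l_j)_\lambda=\{u_j:u\in\mathfrak s_\lambda\}\qquad(\lambda\ne0).\tag{8}$$
Let $w\in(\mathfrak l_j)_\lambda$, with $\lambda\in\chi$. Fix a large $r$, and let $j^r$ be the $r$-fold iterate of the construction $j\mapsto j^1$. Since $\mathfrak l_{j^r}\to\mathfrak l_j$ is a surjective $G$-map, there is $D\in\mathfrak l$ with $D_j=w$ and with $D_{j^r}$ of weight $\lambda$.

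The operator $D$ is a Lie polynomial, of some degree $d$, in generators of flows. Work in the free nilpotent group of step $d(r+1)$ on these generators. There $\exp(tD)$ is a product of boundedly many elements of the generating one-parameter groups, with times $O(t^{1/d})$. Let $\tau_t\in\mathrm{Aut}(Y,\nu)$ be the corresponding product of flows. By (7),
$$f\circ\tau_t=\sum_{i\le r}\frac{t^i}{i!}D^if+O_P(t^{r+1}).$$
Consequently
$$j(\tau_ty)=\psi_y\Big(\sum_{i=1}^rt^iw_i(y)\Big)+O_P(t^{r+1}),\qquad w_1=w.$$

The coefficients $w_i$ depend on $D$ only through $D_{j^r}$. Hence $w_i(ay)=e^{-i\lambda(a)}a\,w_i(y)$. By recurrence and ergodicity, $w_i$ is a constant vector of weight $i\lambda$. So $P(t)=\sum t^iw_i$ is a curve in $U^\chi$, and
$$j(\tau_ty)=E_y(P(t))+O_P(t^{r+1}).$$

Take $a$ with $\lambda(a)=-1$. Since $P(e^{-k}t)=a^kP(t)$, we obtain
$$j(a^{-k}\tau_{e^{-k}t}\,a^ky)=E_y(P(t))+O_P(e^{Ck-(r+1)k}),$$
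with $C$ independent of $r$. For $r>C$ the error tends to $0$, while the left side has law $j_*\nu$. Thus $P(t)\in S_j$, and $w=P'(0)$ is tangent to $S_j$. This proves (8).

By (8), $W_j$ is the sum of the nontrivial irreducible submodules of $\mathfrak l_j$. For $j=j_0\times j'$, the projection $W_j\to W_{j_0}$ is injective on nonzero weight spaces, and hence injective. An element of $\mathfrak d$ is determined by its images in these models. It follows that $W\cong W_{j_0}$ and $\mathfrak l=W\oplus\mathfrak l^G$.

Finally, $[\mathfrak l^G,W]\subset W$. So $W+[W,W]$ is a subalgebra, and it equals $\mathfrak l$. $\square$

*Proof of Theorem 2.2.* By Claim 5.3 and Proposition 6.1, $D\mapsto D_\iota$ embeds $W$ in $V$, and $W_\lambda\cong\mathfrak s_\lambda$ for $\lambda\neq0$. A compact group extension has zero relative entropy, so the fiber entropies of $\nu$ and $\hat\mu$ agree. The theorem follows from (6). $\square$

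## 7. THE CENTRALIZER

For the remainder of the paper, $\mu$ is given by a smooth positive density. Write $V=V^G\oplus V'$ as $G$-modules. By Claim 5.3, $D\mapsto D_\iota$ identifies $W$ with $V'$.

Let $Z^+$ be the semigroup of measure-preserving $\Gamma$-equivariant maps $X\to X$, and let $Z$ be its group of invertible elements. The group $K$ embeds in $Z$ by right translations. The goal of this section is the following.

**Proposition 7.1.** *The group $Z$ is a Lie group. There is a linear surjection $u\mapsto u_\iota$ from $\mathrm{Lie}(Z)$ onto $V^G$, with kernel $\mathrm{Lie}(K)$. For each $u$ and almost every $x$, the curve $t\mapsto\iota(\exp(tu)x)$ has approximate derivative $F(x)u_\iota$ at $0$.*

### 7.1. Equivariant maps near a model.

For equivariant maps $s,s'$ from $X$ to a bounded $\Gamma$-manifold, let $|s,s'|$ be the smallest median of $d(s,s')$. By Lemma 3.2, $d(s,s')=O^*(|s,s'|)$. So for small $c$, the quantity $|s,s'|^c$ is comparable to the complete metric $\int d(s,s')^c$, which defines convergence in measure.

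Let $\mathcal E$ be the space of equivariant maps $p\colon X\to\mathrm{Fr}(M)$, and let $\bar p\colon X\to M$ denote the base map of $p$.

**Lemma 7.2.**

(a) *Let $j$ be a model. If $s$ is equivariant and close to $j$, there is $w\in U^G$ with $|w|\asymp|s,j|$ and $s=\exp(F_jw)+O^*(|w|^2)$. The constants are the same for all the models $j\circ z$, $z\in Z^+$.*

(b) *There is an open neighborhood $\mathcal U$ of $F$ in $\mathcal E$ such that, for $p\in\mathcal U$ and small $w\in V^G$, there is $p_w\in\mathcal E$ with*
$$p_w=p+O^*(|w|),\qquad\bar p_w=\exp(pw)+O^*(|w|^2),$$
*uniformly in $p$.*

(c) *After shrinking $\mathcal U$, for every $p\in\mathcal U$ and $v\in V'$ there are fiber-preserving $\tau_t\in\mathrm{Aut}(Y,\nu)$ with*
$$\bar p(\tau_ty)=\exp(t\,p(y)v)+o_P(t).$$

*Proof.* (a) Let $\varepsilon=|s,j|$. Put $b=F_j^{-1}\exp_j^{-1}s$ where $d(s,j)$ is below a small fixed radius, and $b=0$ elsewhere. Taylor's formula gives $b(\sigma x)=\sigma b(x)+O^*(\varepsilon^2)$. Apply Proposition 4.1 to the linear action on $U$. It gives an equivariant map within $O^*(\varepsilon^2)$ of $b$. By (F1), this map is a constant $w\in U^G$. Since $\|F_j^{\pm1}\|=O^*(1)$, we have $|w|\asymp\varepsilon$.

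(b) By Lemma 3.2, $\|p^{\pm1}\|=O^*(1)$ uniformly for $p$ near $F$. As $w$ is fixed by $\Gamma$, the map $\exp(pw)$ has defect $O^*(|w|^2)$. Proposition 4.1 gives an equivariant map $s=\exp(pw)+O^*(|w|^2)$.

Move $p(x)$ to $s(x)$ by parallel transport along a shortest geodesic. Identify the frames over $s$ with $\mathrm{GL}(V)$ by orthonormal trivializations, and use a right-invariant metric on $\mathrm{GL}(V)$. A generator $\sigma$ acts by a bounded left multiplication and by right multiplication by $\sigma^{-1}$. So this cocycle satisfies the hypotheses of Section 4, uniformly in $s$. The transported frame has defect $O(d(s,\bar p))=O^*(|w|)$. A second application of Proposition 4.1 gives $p_w$ over $s$.

(c) The pair $(\bar p,p)$ is a model, and $D\mapsto D_{\bar p}$ is a $G$-map from $W$ to $V'$. We claim it is injective for $p$ near $F$. Otherwise there are $p_i\to F$ and unit vectors $u_i$ in some $\mathfrak s_\lambda$ with $\bar p_i\circ\varphi^t_{u_i}=\bar p_i$. A limit $u$ satisfies $\iota\circ\varphi_u^t=\iota$, contradicting Claim 5.3.

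The map is therefore onto $V'$. Write the preimage of $v$ in a fixed basis of $W$ consisting of generators of flows, and apply (7). $\square$

### 7.2. Nearby equivariant maps preserve volume.

**Proposition 7.3.** *For every $p\in\mathcal U$ we have $\bar p_*\mu_X=\mu$.*

Embed $M$ in a Euclidean space. Write $H(\mu',\delta)$ for the entropy of a measure $\mu'$ with respect to the grid of cubes of side $\delta$.

**Claim 7.4.** *There is $c_1>0$ such that, if $\mu'$ is an average of ergodic $\Gamma$-invariant measures different from $\mu$, then*
$$\limsup_{\delta\to0}\frac{H(\mu',\delta)}{\log(1/\delta)}\le n-c_1.$$

*Proof.* Let $\mathsf M$ denote averaging of functions over $\Sigma$, and let $\Lambda\ge2$ bound the Lipschitz constants of the generators. Fix a countable dense family of smooth functions $f$ with $\int f\,d\mu=0$. Every ergodic $\mu''\ne\mu$ has $\int f\,d\mu''>2$ for some $f$ in the family, and then $\mu''(\mathsf M^kf>2)\to1$.

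Given $\eta>0$, we can therefore choose finitely many $f$ such that the union $B_k$ of the sets $\{\mathsf M^kf>2\}$ has $\mu'(B_k)>1-\eta$ for large $k$. For a small $c>0$, the $c\Lambda^{-k}$-neighborhood of $B_k$ lies in the union of the sets $\{\mathsf M^kf>1\}$. By the spectral gap, this union has volume $O(\theta^{2k})$.

Hence $B_k$ meets $O(\theta^{2k}\Lambda^{nk})$ cubes of side $\Lambda^{-k}$. Letting $\eta\to0$ proves the claim with $c_1=2\log(1/\theta)/\log\Lambda$. $\square$

*Proof of Proposition 7.3.* Suppose $\bar p_*\mu_X\ne\mu$. The same then holds throughout a closed ball $\mathcal B\subset\mathcal U$ about $p$. We construct an average of the corresponding measures that violates Claim 7.4.

Fix bases of $V^G$ and $V'$, and a large integer $q$. Let $w_i$, $i\ge i_0$, be independent random vectors, uniform on the grid of mesh $1/q$ in the half-open unit cube of $V^G$. Define
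$$p_{i_0}=p,\qquad p_{i+1}=(p_i)_{q^{-i}w_i}.$$
If $i_0$ is large, all $p_i$ lie in $\mathcal B$ and converge to a random $p_\infty\in\mathcal B$. Moreover $p_\infty=p_i+O^*(q^{-i})$, with constants independent of $q$. Let $\mu'$ be the average of the ergodic measures $(\bar p_\infty)_*\mu_X$.

Fix $i$ and put $\varepsilon=q^{-i}$. Let $y$ have law $\nu$, and let $v$ be uniform on the analogous grid in $V'$, independently of each other and of the $w_k$. Take $\tau_\varepsilon$ from Lemma 7.2(c) for $p_\infty$ and $v$; the construction depends measurably on these data. Identify the fibers with $M$ as in Section 3.4. Since $\tau_\varepsilon$ preserves $\nu$, the point $\xi=\bar p_\infty(\tau_\varepsilon y)\in M$ has law $\mu'$.

By Lemma 7.2 and dominated convergence, as $i\to\infty$,
$$\xi=\bar p_i(y)+\varepsilon\,p_i(y)\zeta+O^*(\varepsilon/q)+o_P(\varepsilon),\qquad\zeta=w_i+v.\tag{9}$$
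The vector $\zeta$ is uniform on $q^n$ points and is independent of $\Theta=(y,w_{i_0},\dots,w_{i-1})$.

Let $\mathcal G$ be the event that $\|p_i(y)^{\pm1}\|\le R$ and that the error in (9) is at most $R\varepsilon/q$. Given $\eta>0$, there is $R$, independent of $q$, such that $\mathbb P(\mathcal G)\ge1-\eta$ for all large $i$.

Let $\xi_k$ be the cube of side $q^{-k}$ containing $\xi$. On $\mathcal G$, once $\Theta$ is known, $\xi_i$ takes at most $C$ values. Once $\Theta$ and $\xi_{i+1}$ are known, $\zeta$ takes at most $C$ values. Here $C$ depends on $R$ but not on $q$. Therefore
$$H(\xi_{i+1}\mid\xi_i)\ge\mathbb P(\mathcal G)\big(H(\zeta\mid\Theta,\mathcal G)-2\log C\big)\ge(1-\eta)\,n\log q-\log2-2\log C.$$
The left side equals $H(\mu',q^{-i-1})-H(\mu',q^{-i})$. Take $\eta<c_1/(2n)$ and then $q$ large. Summing over $i$ contradicts Claim 7.4. $\square$

### 7.3. Lifts and invertibility.

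**Lemma 7.5.**

(a) *For small $w\in V^G$ there is $z_w\in Z^+$ with $\iota z_w=\exp(Fw)+O^*(|w|^2)$.*

(b) *If $z_i\in Z^+$ and $\iota z_i\to\iota$, then $k_iz_i\to\mathrm{id}$ for some $k_i\in K$. If $\iota z=\iota$, then $z\in K$.*

(c) *If $z\in Z^+$ and $\iota z$ is sufficiently close to $\iota$, then $z\in Z$.*

*Proof.* (a) Let $p=F_w$ be given by Lemma 7.2(b). By Proposition 7.3, $\bar p$ has law $\mu$, so we may write $p(x)=F_0(\bar p(x))c(x)$. Equivariance gives
$$c(\gamma x)=\kappa(\gamma,\bar p(x))\,\gamma c(x)\gamma^{-1}.$$
Invariant polynomials of bounded degree embed $K\backslash\mathrm{End}(V)$ equivariantly in a $G$-module. By (F1), $Kc(x)$ is a constant coset $Kc_0$, invariant under conjugation by $G$. The $G$-orbit of $c_0$ is then bounded, so $c_0$ commutes with $G$.

Thus $z_w(x)=(\bar p(x),c(x)c_0^{-1})$ is equivariant. Its law is invariant and projects to $\mu$. The average of the $K$-translates of this law is the ergodic measure $\mu_X$, so the law itself is $\mu_X$.

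(b) For $x=(m,k)$, write $z_i(x)=(s_i(x),kc_i(x))$. Then
$$\kappa(\gamma,m)\,k\,c_i(\gamma x)=\kappa(\gamma,s_i(x))\,k\,c_i(x).$$
Since $s_i$ has law $\mu$ and tends to $\iota$, Lusin's theorem gives $\kappa(\gamma,s_i(x))-\kappa(\gamma,m)\to0$ in measure. So $c_i\circ\gamma-c_i\to0$ in $L^2$. By (1), $c_i$ is asymptotically constant. If $s_i=\iota$, it is constant.

(c) Let $\varepsilon=|\iota z,\iota|$. Lemma 7.2(a), applied to the model $\iota z$, gives $w$ with $\iota=\exp((F\circ z)w)+O^*(\varepsilon^2)$. Hence $|\iota z_wz,\iota|=O(\varepsilon^2)$. Iterating and using (b), we find $z_i'\in Z^+$ with $z_i'z\to\mathrm{id}$. So every measurable set is a limit of preimages under $z$, and $z$ is invertible. $\square$

### 7.4. Proof of Proposition 7.1.

Put $\|z\|=|j_0z,j_0|$. For $z\in Z$ near the identity, let $w(z)$ and $v(z)$ be the vectors given by Lemma 7.2(a) for $j_0z$ and $\iota z$, respectively. Then
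$$|w(z)|\asymp\|z\|,\qquad|v(z)|\asymp|\iota z,\iota|\le\|z\|.$$

If $\|z\|,\|z'\|\le\varepsilon$, then $|j_0z,j_0z'|\le C(|w(z)-w(z')|+\varepsilon^2)$. So, in the right-invariant metric $\int d(j_0z,j_0z')^c$, every small ball in $Z$ is covered by boundedly many balls of half the radius. Small closed balls are therefore totally bounded. They are complete by Lemma 7.5(c). Hence $Z$ is locally compact.

Since $F_{j_0}\circ z\to F_{j_0}$ in measure as $z\to\mathrm{id}$, composing expansions gives
$$w(z^2)=2w(z)+o(\|z\|).$$
Thus $Z$ has no small subgroups, and it is a Lie group by the Gleason–Yamabe theorem [MZ]. The same relation gives $\|\exp u\|=O(|u|^{0.9})$.

Now compose the expansions of $\iota z$ and $\iota z'$, using $F\circ z'=F+O^*(\|z'\|)$. This gives
$$|v(zz')-v(z)-v(z')|\le C\big(|v(z)|+|v(z')|\big)\big(\|z\|+\|z'\|\big).\tag{10}$$
Taking $z=z'=\exp(2^{-k}u)$, we see that $u_\iota=\lim_k2^kv(\exp(2^{-k}u))$ exists. For small $u$,
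$$|u_\iota-v(\exp u)|\le C|u|^{0.9}\,|v(\exp u)|.\tag{11}$$
By (10) and the Campbell–Hausdorff formula, $u\mapsto u_\iota$ is additive. It is locally bounded, hence linear. By (11) and Lemma 7.5(b), its kernel is $\mathrm{Lie}(K)$.

Let $w\in V^G$. By Lemma 7.5, there are $u_t\to0$ with $\exp u_t\in Kz_{tw}$. Then $v(\exp u_t)=tw+O(t^2)$, and (11) gives $(u_t)_\iota=tw+o(t)$. So the map is onto.

Finally, $\iota\circ\exp(tu)=\exp(tFu_\iota)+O^*(|t|^{1.8})$. The probability that the error exceeds $|t|^{1.5}$ is therefore $O(|t|^c)$ for some $c>0$. So the expected proportion of such exceptional $t$ in $2^{-k-1}\le|t|\le2^{-k}$ is summable in $k$. For almost every $x$, the exceptional $t$ have density zero at $0$. $\square$

## 8. PROOF OF THEOREM 2.1

### 8.1. Relations among the flows.

Let $Q$ be the simply connected Lie group with Lie algebra $\mathfrak q=\mathfrak g\ltimes\mathfrak l$. By Proposition 6.1, each $D$ in $\mathfrak g_\lambda$ or $\mathfrak l_\lambda$, $\lambda\ne0$, generates a flow $\varphi_D^t$ on $Y$. Call
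$$(\exp tD,\varphi_D^t)\in Q\times\mathrm{Aut}(Y,\nu)$$
a *letter* of weight $\lambda$. Let $\mathcal R$ be the group generated by all letters.

**Lemma 8.1.** *If the weights of a word lie in an open half-space and the word is trivial in $Q$, then it is trivial in $\mathcal R$.*

*Proof.* Let $\tau$ be the automorphism defined by the word. It preserves fibers. Choose $a\in A$ on which all its weights are negative. Then $\tau_k=a^k\tau a^{-k}$ is given by the same word with times $O(e^{-ck})$, and that word is still trivial in $Q$.

By Taylor's formula on $Q$, the truncated product in (7) equals $1+O(e^{-crk})$ in the enveloping algebra. Hence $j_0\tau_k=j_0+O_P(e^{-crk})$ for every $r$. Conjugating back gives $j_0\tau=j_0+O_P(e^{(C-cr)k})$. For large $r$, this forces $\tau=\mathrm{id}$. $\square$

Thus every subgroup of $Q$ generated by weight spaces in an open half-space has a canonical lift to $\mathcal R$. We use the same notation for an element and its lift.

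**Lemma 8.2.** *For each $q$, a word of length $q$ in sufficiently small letters that is trivial in $Q$ is central in $\mathcal R$.*

*Proof.* Choose a plane in $\mathfrak a$ on which any two linearly independent weights of $\mathfrak q$ remain independent. Restriction to this plane orders the coarse weights cyclically as $\chi_1,\dots,\chi_{2l}$, with $\chi_{i+l}=-\chi_i$. Any $l$ consecutive ones lie in an open half-space.

Let $Q_i=\exp\mathfrak q^{\chi_i}$. The products
$$Q_i^+=Q_{i+1}\cdots Q_{i+l-1},\qquad Q_i^-=Q_{i+l+1}\cdots Q_{i+2l-1}$$
are groups normalized by $Q_i$ and by $Q_{i+l}$. By Lemma 8.1, these conjugation relations hold in $\mathcal R$.

Let $\mathcal R_0$ be the group of $r\in\mathcal R$ whose image $h\in Q$ centralizes $\mathfrak a$ and which conjugate the lift of every $Q_i$ exactly as $h$ conjugates $Q_i$.

*Step 1: opposite weights.* The space $\mathfrak q^{\chi_{i+l}}\oplus\mathfrak q^{\chi_i}\oplus\mathfrak q_0$ is a subalgebra. So for small $x\in Q_i$ and $x'\in Q_{i+l}$, we can write $xx'=x_1'x_1h$ in $Q$. Here $x_1'\in Q_{i+l}$, $x_1\in Q_i$, and $h\in\exp\mathfrak q_0$ are all small. We claim that the element $r=(x_1'x_1)^{-1}xx'$ of $\mathcal R$ lies in $\mathcal R_0$.

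As $r$ is a word in $Q_i$ and $Q_{i+l}$, it conjugates $Q_i^\pm$ as $h$ does. It remains to treat $Q_i$ and $Q_{i+l}$ themselves.

Let $D\in\mathfrak q_\lambda$ with $\lambda\in\pm\chi_i$. Every simple factor has an irreducible root system of rank at least $2$, so there is a root $\beta$ neither proportional nor orthogonal to $\lambda$. Take an $\mathfrak{sl}_2$-triple $X_\beta,X_{-\beta},H_\beta$. Then
$$\lambda(H_\beta)D=[X_\beta,[X_{-\beta},D]]-[X_{-\beta},[X_\beta,D]],\qquad\lambda(H_\beta)\ne0.$$
So $\mathfrak q_\lambda$ is spanned by brackets of two vectors whose weights are independent and not proportional to $\lambda$. The one-parameter group of such a bracket is contained in $\langle Q_k,Q_{k'}\rangle$, where $k,k'\ne i,i+l$ and $\chi_k,\chi_{k'}$ lie in an open half-space. By Lemma 8.1, $r$ conjugates this group as $h$ does. These one-parameter groups generate $Q_i$ and $Q_{i+l}$, which proves the claim.

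*Step 2: normal form.* Call a product $x_ix_{i+1}\cdots x_{i+2l-1}r$ an *$i$-form* if the $x_k\in Q_k$ are small and $r\in\mathcal R_0$. An $i$-form can be rewritten as an $(i+1)$-form as follows. Move $x_i$ past $Q_i^+$ by conjugation, and past $Q_{i+l}$ by Step 1. Move the resulting element of $\mathcal R_0$ to the right end. Then move the new element of $Q_i$ past $Q_i^-$. The new factors tend to the identity with the old ones.

Left multiplication by a small element of $Q_i$ preserves $i$-forms. By induction, a word of length $q$ in sufficiently small letters is a $1$-form $x_1\cdots x_{2l}r$.

If the word is trivial in $Q$, then $x_1\cdots x_{2l}$ centralizes $\mathfrak a$. Local product coordinates on $Q$ then force every $x_k$ to be trivial. So the word lies in $\mathcal R_0$ and has trivial image in $Q$. It therefore commutes with all letters. $\square$

### 8.2. Construction of the Lie group.

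A fiber-preserving automorphism of $Y$ commuting with $G$ has the form $[g,x]\mapsto[g,zx]$ with $z\in Z$. We identify $Z$ with this group of automorphisms.

Let $\mathcal N$ be the closure of the image of $\mathcal R$ in $\mathrm{Aut}(Y,\nu)$. Let $Z_0$ be the group of fiber-preserving elements of the center of $\mathcal N$. It is a closed subgroup of $Z$, and hence a Lie group by Proposition 7.1.

The nonzero weight spaces generate $\mathfrak q$. By Chow's theorem there is $q$ such that, for every $\delta>0$, the words of length $q$ in $\delta$-small letters cover a neighborhood of the identity in $Q$. By Lemma 8.2, these words define a continuous local homomorphism from $Q$ to $\mathcal N/Z_0$. Since $Q$ is simply connected, it extends to a homomorphism $\vartheta$.

Let $L\subset Q$ be the connected subgroup with Lie algebra $\mathfrak l$, and put
$$\tilde L=\{(\ell,\tau)\in L\times\mathcal N:\ \tau Z_0=\vartheta(\ell)\}.$$
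This Polish group is an extension of $L$ by $Z_0$, hence a Lie group [MZ]. It acts on $Y$ preserving fibers, since $L$ has trivial image in $G$.

Composition with $z\in Z$ permutes the models. By Proposition 5.2, $Z$ normalizes every $S^\chi$, and so acts on $\mathfrak l$ by automorphisms commuting with $G$. This action is Borel, hence continuous. The homomorphism $\vartheta$ is $Z$-equivariant, as can be checked on letters. Therefore
$$H_1=\tilde L\rtimes Z$$
is a Lie group acting on $(Y,\nu)$ and preserving fibers. The group $G$ acts on $H_1$ by automorphisms, fixing $Z$ pointwise, and $g\cdot h$ acts on $Y$ as $ghg^{-1}$. By Mackey's point realization theorem, we may take the action to be Borel.

This action descends to $X$. Write $h[g,x]=[g,\alpha_g(h)x]$. Equivariance under $G$ shows that $\alpha(h)=\alpha_g(g\cdot h)$ is almost surely independent of $g$. The relation $[g,x]=[g\gamma^{-1},\gamma x]$ then gives
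$$\gamma\,\alpha(h)\,\gamma^{-1}=\alpha(\gamma\cdot h).\tag{12}$$

As a $G$-module, $\mathfrak h_1=\mathrm{Lie}(H_1)$ is $W\oplus\mathfrak h_1^G$. The first summand is spanned by generators of $G$-conjugates of the flows $\varphi_u$. The second acts on $Y$ through a surjection onto $\mathrm{Lie}(Z)$. Claim 5.3 and Proposition 7.1 thus define a linear *surjection*
$$\mathfrak h_1\to V,\qquad u\mapsto u_\iota.$$
For $u$ in a basis of $\mathfrak h_1$, almost every curve $t\mapsto\iota(\exp(tu)y)$ has approximate derivative $F(y)u_\iota$ at $0$.

### 8.3. Orbits have positive measure.

The next lemma adapts [Fed, 3.1.4].

**Lemma 8.3.** *Let a Lie group act measurably on $(Y,\nu)$ preserving $\nu$, let $u_1,\dots,u_q$ be a basis of its Lie algebra, and let $f\colon Y\to\mathbb R^d$ be measurable. Suppose that for each $i$ and almost every $y$, the function $t\mapsto f(\exp(tu_i)y)$ is approximately differentiable at $0$. Then for almost every $y$, the function $h\mapsto f(hy)$ is approximately differentiable at the identity, with these partial derivatives.*

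*Proof.* We treat $f(\exp(t_1u_1)\cdots\exp(t_iu_i)y)$ by induction on $i$. Suppose the claim holds for $i-1$, with derivative $J(y)$. This means that the error, rescaled from the ball of radius $\delta$, tends to $0$ in Lebesgue measure as $\delta\to0$. By Egorov's theorem, the convergence is uniform for $y$ in a set $B$ of measure close to $1$.

For almost every $y\in B$, zero is a density point of $\{t:\exp(tu_i)y\in B\}$ and a point of approximate continuity of $t\mapsto J(\exp(tu_i)y)$. For such $y$, expand first in $t_1,\dots,t_{i-1}$ at the point $\exp(t_iu_i)y$, and then in $t_i$. This gives the claim for $i$. $\square$

*Proof of Theorem 2.1.* By Lemma 8.3, invariance of $\nu$, and Fubini's theorem, the following holds for almost every $x\in X$. The map $h\mapsto\iota(hx)$ from $H_1$ to $M$ is approximately differentiable almost everywhere, with surjective derivative. Up to a null set, $H_1$ is then a countable union of sets on which this map is Lipschitz [Fed, 3.1.8]. By the coarea formula, preimages of $\mu$-null sets are Haar null.

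The subgroup $K\subset H_1$ acts transitively on the fibers of $\iota$, and the conditional measures on these fibers are Haar measures. Averaging over $K$, we see that preimages of $\mu_X$-null sets under $h\mapsto hx$ are also null. In particular, almost every orbit of the open subgroup $H_2=H_1^\circ K$ has positive measure.

By (12), $\Gamma$ permutes these orbits. By ergodicity there are finitely many of them, all of the same measure. Thus
$$X=\bigsqcup_{i=1}^kH_2/\Delta_i',$$
where each $\Delta_i'$ is a closed subgroup of finite covolume. By (12), each $\gamma$ agrees almost everywhere with a map satisfying $\gamma(hx)=(\gamma\cdot h)\gamma(x)$ everywhere.

The Lie algebra of the stabilizer of $x$ is a $\Gamma$-equivariant function of $x$. By (F1), it is constant and $G$-invariant. So the stabilizers have a common identity component $H_0$, which is closed, normal, and $G$-invariant. Put $H=H_2/H_0$ and $\Delta_i=\Delta_i'/H_0$. The $\Delta_i$ are lattices, and $K$ embeds in $H$ because it acts freely.

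The Lie algebra of $H_0$ is a submodule of $W\oplus\mathfrak h_1^G$. It meets $W$ trivially, and it meets $\mathfrak h_1^G$ in the kernel of the map to $\mathrm{Lie}(Z)$. Hence
$$\dim H=\dim V'+\dim Z=\dim V'+\dim V^G+\dim K=n+\dim K.$$
Finally, $\iota$ identifies $K\backslash X$ with $(M,\mu)$. $\square$

## REFERENCES

[BHV] B. Bekka, P. de la Harpe, and A. Valette, *Kazhdan's property (T)*, Cambridge University Press, 2008.

[BL] J. Bahnmüller and P.-D. Liu, *Characterization of measures satisfying the Pesin entropy formula for random dynamical systems*, J. Dynam. Differential Equations 10 (1998).

[BRHW1] A. Brown, F. Rodriguez Hertz, and Z. Wang, *Smooth ergodic theory of $\mathbb Z^d$-actions*, Parts 1–3, arXiv preprint, 2016.

[BRHW2] A. Brown, F. Rodriguez Hertz, and Z. Wang, *Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds*, arXiv:1609.05565.

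[BrL] A. Brown and H. Lee, *Positive entropy actions by higher-rank lattices*, arXiv:2409.05991.

[DSVX] D. Damjanović, R. Spatzier, K. Vinhage, and D. Xu, *The Zimmer program for partially hyperbolic actions*, Acta Math. 236 (2026).

[Fed] H. Federer, *Geometric measure theory*, Springer, 1969.

[FM1] D. Fisher and G. Margulis, *Local rigidity for cocycles*, Surveys in Differential Geometry VIII, 2003.

[FM2] D. Fisher and G. Margulis, *Almost isometric actions, property (T), and local rigidity*, Invent. Math. 162 (2005).

[Fur] H. Furstenberg, *A note on Borel's density theorem*, Proc. Amer. Math. Soc. 55 (1976).

[GS] E. Goetze and R. Spatzier, *Smooth classification of Cartan actions of higher rank semisimple Lie groups and their lattices*, Ann. of Math. 150 (1999).

[HS] M. Hochman and P. Shmerkin, *Local entropy averages and projections of fractal measures*, Ann. of Math. 175 (2012).

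[KL] A. Katok and J. Lewis, *Global rigidity results for lattice actions on tori and new examples of volume-preserving actions*, Israel J. Math. 93 (1996).

[KS] A. Katok and R. Spatzier, *Invariant measures for higher-rank hyperbolic abelian actions*, Ergodic Theory Dynam. Systems 16 (1996).

[KT] G. Kun and A. Thom, *Inapproximability of actions and Kazhdan's property (T)*, arXiv preprint, 2019.

[LM] H. Lee and A. Maldonado, *On the classification of volume-preserving Anosov actions by higher-rank lattices*, arXiv:2611.36597.

[MZ] D. Montgomery and L. Zippin, *Topological transformation groups*, Interscience, 1955.

[RHW] F. Rodriguez Hertz and Z. Wang, *Real-analytic actions of higher-rank lattices preserving an ergodic volume*, arXiv:2611.27557.

[Sto] D. Stowe, *The stationary set of a group action*, Proc. Amer. Math. Soc. 79 (1980).

[SV] R. Spatzier and K. Vinhage, *Cartan actions of higher rank abelian groups and their classification*, J. Amer. Math. Soc. 37 (2024).

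[Zim1] R. Zimmer, *Ergodic theory and semisimple groups*, Birkhäuser, 1984.

[Zim2] R. Zimmer, *Actions of semisimple groups and discrete subgroups*, Proceedings of the ICM, Berkeley, 1986.

[Zim3] R. Zimmer, *Spectrum, entropy, and geometric structures for smooth actions of Kazhdan groups*, Israel J. Math. 75 (1991).
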